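\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}
\title[Cancelling $J$-holomorphic spheres]
{Cancelling $J$-holomorphic spheres and the sharpness of Welschinger's bounds in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

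\begin{abstract}
First, we prove a Whitney trick for $J$-holomorphic spheres in dimension at least six: two homotopic spheres with opposite signs can be removed by changing the tame almost complex structure, without creating any other sphere. Then we determine the least possible number of real spheres through a real configuration of points in a monotone manifold of odd complex dimension $n\geq3$ with orientable real locus. In particular, Welschinger's lower bounds for $\CP^3$ are sharp in every degree and for every positive number of real points, which answers a question of Welschinger. In contrast, for $\CP^n$ with $n\geq5$ the number of real spheres through real points can be reduced to at most one.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n\geq6$, $\tau$ is an anti-symplectic involution, and $L=\mathrm{Fix}(\tau)$. We write $\CJ$ for the space of smooth $\omega$-tame almost complex structures with $\tau_*J=-J$. We fix a class $A\in H_2(M,\ZZ)$ and a $\tau$-invariant set $\bx$ of $k$ points, at least one of which lies in $L$, such that
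\begin{equation}\label{dim}
c_1(A)+n-3=(n-1)k .
\end{equation}
A \emph{$J$-curve} is a real stable $J$-holomorphic map of genus zero and class $A$ through $\bx$. We call $M$ \emph{monotone} if $[\omega]$ is a positive multiple of $c_1$.

For monotone $M$ and $n=3$, Welschinger \cite{W2,W3} found a signed count of $J$-curves which does not depend on the generic $J$. Cho \cite{C} and Solomon \cite{S} obtained such counts from moduli spaces of discs. The absolute value of the count bounds the number of $J$-curves from below. We show that this bound is attained.

\medskip
{\bf Theorem A.}
{\it Let $M$ be monotone of dimension six, let $L$ be orientable, and suppose that the doubling map $\pi_2(M,L)\to H_2(M,\ZZ)$ is injective. Then there is $J\in\CJ$ for which the number of $J$-curves is the absolute value of the Welschinger invariant. In particular this holds for $(\CP^3,\RP^3)$ and for the ellipsoid quadric, in every degree and for every $\bx$.}

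\medskip
The cancellation of reducible curves in \cite{C} breaks down in higher dimensions. For projective spaces we show that the lower bounds themselves disappear.

\medskip
{\bf Theorem B.}
{\it Let $(M,L)=(\CP^n,\RP^n)$ with $n\geq5$, and let $\bx\subset\RP^n$. In every degree satisfying (\ref{dim}) there is $J\in\CJ$ with at most one $J$-curve.}

\medskip
The method also works without an involution.

\medskip
{\bf Theorem C.}
{\it Let $M$ be closed, simply connected and monotone, of dimension $2n\geq6$, and assume (\ref{dim}) with $k\geq1$. There is a tame $J$ for which the number of $J$-holomorphic spheres of class $A$ through $k$ given points is the absolute value of the Gromov--Witten invariant.}

\medskip
In each theorem the curves are embedded and regular, so the same number occurs for all nearby $J$.

Sharpness was already asked about in \cite{W1}. In his ICM address \cite[\S1.2]{W5}, Welschinger asks whether the bounds are always attained by some generic $J\in\CJ$, and he singles out the projective plane and projective three-space. By neck stretching he had proved this for certain four-manifolds and for the three-dimensional ellipsoid, when at most one point is real \cite{W4,W5}. In $\CP^3$ the invariant vanishes in even degrees, and there Koll\'ar \cite{Ko} and Brugall\'e--Georgieva \cite{BG} found configurations with no real curve. For odd $n$, Solomon and Tukachinsky \cite{ST} defined invariants of $(\CP^n,\RP^n)$ with real point constraints by means of bounding chains. Theorem B shows that for $n\geq5$ no invariant gives a lower bound larger than one that is valid for all generic $J\in\CJ$.

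The main result behind these statements is Theorem \ref{whitney}, which cancels two curves $C_0$ and $C_1$ with opposite signs. Its model is the cancellation of critical points in \cite{Mi}. We join $C_0$ to $C_1$ by a family of symplectic spheres and change $J$ near the three-dimensional set which they sweep out. This change is not small, so it might create curves far away from the family. As the neighborhood shrinks, such curves converge to holomorphic curves with a free boundary on the family. By a reflection theorem of Alexander \cite{A}, the boundary is real analytic, and we arrange that the relevant part of each sphere contains no analytic arc. In this way we make the whole family holomorphic outside a small disc without creating anything (section \ref{sec:abs}). Over the small disc we finish with an explicit equation (section \ref{sec:whitney}). We take limits as currents, as in the work of Doan, Ionel and Walpuski \cite{DW,DIW}.

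Two real curves which pass through $\bx$ in different cyclic orders cannot be joined by such a family. In section \ref{sec:wall} we change the cyclic order by crossing one reducible curve in a prescribed direction. This leads to a general formula for the least number of curves (Theorem \ref{min}). Theorems A, B and C are deduced in section \ref{sec:app}, and the dimension counts are collected in section \ref{sec:mod}.

Our structures are tame, and we do not claim that they are integrable or compatible. The method does not apply in real dimension four, so Welschinger's question for the plane is not settled here. Neither is the case of $\CP^4$.

\section{Orientation, types of curves and cycles}
\subsection{Types and signs}
Let $S=(\CP^1,conj)$, and let $S^+$ be the open upper hemisphere. For $E\subset S^+$ we put $E^\pm=E\cup conj(E)$. All maps, sections and perturbations are equivariant. Whatever is done near a set disjoint from its conjugate is repeated near the conjugate.

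An immersed $J$-curve $u:S\to M$ has a normal Cauchy--Riemann operator $D_u$. It maps the $W^{1,4}$ sections of the normal bundle which vanish at the marked points to $L^4$ forms, and it has index zero by (\ref{dim}). The curve is \emph{regular} if $D_u$ is invertible. Any term of order zero supported in the embedded part of $u(S^+)$ can be added to $D_u$ by changing the normal derivative of $J$.

Let $\mathcal B$ be the space of smooth equivariant maps $S\to M$ of class $A$, with marked points mapped bijectively to $\bx$. The determinant of the linearized problem is a line bundle $\lambda$ over $\mathcal B$, equivariant under $PGL_2(\RR)$. At an immersed $J$-curve it is $\det D_u$, so a regular curve orients it.

A \emph{type} is a $PGL_2(\RR)$-orbit of components of $\mathcal B$. Let $G$ be the abelian group generated by the pairs $[u,o]$, where $o$ orients $\lambda_u$, modulo continuation along paths, reparametrization, and $[u,-o]=-[u,o]$. It has one summand $\ZZ$ or $\ZZ/2$ for each type. If all $J$-curves are irreducible and regular, their sum is an element $w(J)\in G$. Two regular curves are \emph{opposite} if their sum in $G$ is zero. This means that they are joined by a path in $\mathcal B$ along which their orientations disagree.

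\subsection{Tame structures}\label{sec:tame}
A complex structure $J$ on $T_pM$ is tame if and only if the Hermitian form $h(v,v')=i\omega(v,\overline{v'})$, of signature $(n,n)$, is positive on $T_J^{0,1}$. Fix a compatible structure in $\CJ$, and write $T_J^{0,1}$ as a graph over its $(0,1)$-space. The tame structures then become the linear maps of norm less than one. All interpolations are taken in this convex set. The structures whose $(0,1)$-space contains a given vector form a convex subset. So do those whose $(0,1)$-space lies in a given subspace.

If $J$ is tame and $h(v,v)>0$, define a tame structure $r(J,v)$ by
\begin{equation}\label{retr}
T^{0,1}_{r(J,v)}=\CC v\oplus\big(T^{0,1}_J\cap v^{\perp_h}\big).
\end{equation}
It depends smoothly on $J$ and $\CC v$, and it equals $J$ if $v\in T_J^{0,1}$. If $v$ is a $(0,1)$-vector for a positive complex structure on a symplectic plane $P$, then $P$ is a complex line for $r(J,v)$.

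We say that $J$ is \emph{$\Lambda$-tame} if $|v|^2+|Jv|^2\leq\Lambda\,\omega(v,Jv)$ for all $v\in TM$, in a fixed invariant metric.

\subsection{Cycles}
Fix $\Lambda$ so large that all structures under consideration are $\Lambda$-tame. A \emph{cycle} is a closed integral $2$-current $T$ of class $A$, with $\tau_*T=-T$, whose support is connected and contains $\bx$, and whose unit tangent $2$-vector satisfies
\begin{equation}\label{pos}
\omega(\vec T)\geq1/\Lambda\quad\text{almost everywhere.}
\end{equation}
A current is \emph{$J$-holomorphic} on a set if almost all of its tangent planes there are positively oriented complex lines. A \emph{$J$-cycle} is a cycle which is $J$-holomorphic everywhere. Every $J$-curve gives a $J$-cycle. We use the following facts.

\smallskip
(C1) \emph{Cycles form a compact metrizable space, on which the support is continuous.} This follows from the Federer--Fleming theorem \cite{F}. Indeed, by (\ref{pos}) and the isoperimetric inequality, the mass $m(r)$ in a small ball centered on the support satisfies $m\leq C(m')^2$, so $m(r)\geq cr^2$.

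\smallskip
(C2) \emph{Let $T_\nu\to T$, where $T_\nu$ is $J_\nu$-holomorphic in an open set $O$. At almost every point $p\in O$ of $T$, the vector $\vec T(p)$ is a positive combination of vectors $v\wedge J'v$, where $J'$ is a limit point of some $J_\nu(p_\nu)$ with $p_\nu\to p$.} Indeed, a continuous $2$-form which is positive on these vectors is positive on $T_\nu$ near $p$, hence nonnegative on $T$ near $p$. In particular $T$ is $J$-holomorphic wherever $J(p)$ is the only limit point.

\smallskip
(C3) \emph{If $J$ is smooth and a closed integral current $T$ is $J$-holomorphic in $O$, then the singular set of $T$ in $O$ is discrete.} This is the theorem of De Lellis, Spadaro and Spolaor \cite{DSS} on semicalibrated currents. If $O=M$, then $T$ is a finite sum of closed $J$-holomorphic curves (see \cite{DW}). We obtain unique continuation: if $T$ contains $m$ times an open part of a connected immersed $J$-holomorphic surface in $O$, then it contains $m$ times the whole surface.

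\smallskip
(C4) \emph{In (C2), suppose that the $J_\nu$ are uniformly Lipschitz and converge uniformly. Near a point of $O$ where $T$ is an embedded surface of multiplicity one, the $T_\nu$ are graphs converging in $C^1$.} This is the regularity theorem for almost minimal currents \cite{B}.

\begin{definition}
A structure $J\in\CJ$ is \emph{good} if it is integrable near $L\cup\bx$, there are finitely many $J$-cycles, each is an embedded surface of multiplicity one, any two meet only in $\bx$, and those of genus zero are regular.
\end{definition}

Good structures exist when $M$ is monotone (Lemma \ref{generic}). The germ of $J$ along a curve can be changed as long as the curve stays regular.

\begin{lemma}\label{germ}
Let $J$ be good and let $C$ be a $J$-curve. Let $J^s\in\CJ$, $0\leq s\leq1$, be a smooth path with $J^0=J$, which is constant along $C$, near $L\cup\bx$, and near the other $J$-cycles. Suppose that $C$ is regular for each $J^s$. Then there is a good $J'$, arbitrarily $C^0$-close to $J$, which equals $J^1$ near $C$ and has the same cycles as $J$. It equals $J$ outside any given neighborhood of $C$, and wherever the path is constant.
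\end{lemma}
\begin{proof}
Let $\theta:\RR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Put
$$s_\nu(p)=\theta\big(\log \mathrm{dist}(p,C)/\log\nu\big),\qquad J_\nu(p)=J^{s_\nu(p)}(p).$$
Since $J^s=J$ along $C$, the $J_\nu$ are uniformly Lipschitz and converge uniformly to $J$. Suppose that infinitely many $J_\nu$ have a new cycle. By (C1), (C2) and (C4), these cycles are graphs of nonzero normal sections $\zeta_\nu$ of $C$, which tend to zero in $C^1$. If $D^s$ is the normal operator of $J^s$, then pointwise
$$|D^{s_\nu(z,\zeta_\nu(z))}\zeta_\nu|\leq o(1)\,(|\zeta_\nu|+|\nabla\zeta_\nu|).$$
Hence $\zeta_\nu/\|\zeta_\nu\|_\infty$ is bounded in $W^{1,4}$, and a subsequence converges uniformly to some $\zeta\neq0$ with $|D^0\zeta|\leq C|\zeta|$. By the similarity principle, $\zeta$ has finitely many zeros. Away from them, $\log|\zeta_\nu(z)|-\log\|\zeta_\nu\|_\infty$ is bounded. So along a subsequence $s_\nu(z,\zeta_\nu(z))$ tends almost everywhere to a constant $s$. Then $D^s\zeta=0$, a contradiction.
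\end{proof}

\section{Making a family of surfaces holomorphic}\label{sec:abs}
Let $\Sigma$ be a compact connected surface with boundary, and let $\Theta$ be a compact interval or a point. Let $\Phi:\Sigma\times\Theta\to M$ be an immersion which is symplectic on each $\Sigma\times\{t\}$. Let $K$ be the image of the interior of $\Sigma\times\Theta$, with finitely many points removed. We assume that each point of $K$ has one preimage, that $K\cap\tau K=\emptyset$, and that $K$ is relatively open in a compact invariant set $Y$. The parameter $t$ is a function on $K$. We write $K_t$ for its fibers and $P$ for their tangent planes.

A \emph{slice} is a current $\Phi_*[\Sigma\times\{t\}]-\tau_*\Phi_*[\Sigma\times\{t\}]$. For a closed set $B$, let $\CS(J,B)$ be the set of cycles of the form
$$T=(\text{a finite, possibly empty, sum of slices})+T',$$
where $T'$ satisfies (\ref{pos}) and is $J$-holomorphic outside $B$. The number of slices is bounded by area. So by (C2), $\CS(J,B)$ is compact and upper semicontinuous under uniform convergence of $J$ and Hausdorff convergence of $B$.

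\begin{prop}\label{absorb}
Let $I,I_*\in\CJ$ agree on $Y\setminus(K\cup\tau K)$, and let the slices be $I_*$-holomorphic. Let $B\subset Z$ be compact invariant sets disjoint from $\overline K$, with $I=I_*$ near $Z$. For $B'=\emptyset$ and $B'=B$, let $\CO_{B'}$ be an open neighborhood of $\CS(I,B')$. Then there is $\widehat I\in\CJ$, equal to $I_*$ near $Y$ and to $I$ near $Z$, such that every cycle which is $\widehat I$-holomorphic outside $B'$ lies in $\CO_{B'}$.

It suffices that $\Lambda$ exceed a bound depending only on the tameness constants of $I$ and $I_*$.
\end{prop}

The point is that only whole slices occur. We need a lemma, whose proof is postponed to the end of this section.

\begin{lemma}\label{noarc}
If $t:X\to\RR$ is a smooth submersion, then $X$ has a real analytic structure for which no fiber of $t$ contains a real analytic arc.
\end{lemma}

We also use two classical theorems. By King \cite{Ki}, a closed integral $2$-current in a complex manifold whose tangent planes are positive complex lines is supported on a complex curve. By Alexander \cite{A}, if $\Omega\subset\CC^n$ is open and invariant under conjugation, then a conjugation invariant analytic subset of $\Omega\setminus\RR^n$ of pure dimension one has analytic closure in $\Omega$.

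\begin{proof}[Proof of Proposition \ref{absorb}]
We allow continuous structures. Call one \emph{admissible} if, for both $B'$, all cycles which are holomorphic for it outside $B'$ lie in $\CO_{B'}$. This is a $C^0$-open condition. Nothing will be changed near $Z$.

\emph{Step 1: a small change of $I$.} Suppose first that $\dim K=3$. The condition that a real $3$-plane contain a complex line has codimension $2(n-2)\geq2$. We perturb $I$ generically along $K$, by an amount tending to zero at the ends of $K$. Then $K$ is totally real outside a closed submanifold $N\subset K$ of dimension at most one, which meets each $K_t$ in a discrete set.

Give $K\setminus N$ the analytic structure of Lemma \ref{noarc}. Take its complexification, and extend the complex bundle $TM/(TK\oplus I\,TK)$ to a holomorphic bundle over it. A neighborhood of $K\setminus N$ in the total space maps diffeomorphically into $M$, with complex linear differential along $K\setminus N$. Interpolate between $I$ and this integrable structure in a neighborhood which becomes thin at the ends of $K\setminus N$.

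We obtain a continuous $I_0$, as close to $I$ as we wish and equal to $I$ on $Y\setminus(K\cup\tau K)$. Near each point of $K\setminus N$ there are $I_0$-holomorphic coordinates in which $K\subset\RR^n$, and no fiber contains an analytic arc. If $\dim K=2$, we obtain the same by first thickening $K$ to a three-manifold of which it is a fiber. By semicontinuity we may assume that $\CS(I_0,B')\subset\CO_{B'}$.

\emph{Step 2: making the fibers holomorphic.} Let $v$ span the $(0,1)$-space of $I_*|_P$. Put $I'=r(I_0,v)$ on $K\cup\tau K$, and $I'=I$ on the rest of $Y$. This is continuous, because $I_0-I_*$ tends to zero at the ends of $K$. Its tameness constant is bounded in terms of those of $I$ and $I_*$. Extend it continuously to $M$. Let $J_\nu$ interpolate between $I'$ on $\overline K\cup\tau\overline K$ and $I_0$ outside the $1/\nu$-neighborhood of this set.

We claim that $J_\nu$ is admissible for large $\nu$. Let $T$ be a limit of cycles which are $J_\nu$-holomorphic outside $B'$. It suffices to show that $T\in\CS(I_0,B')$. By (C2), $T$ is $I_0$-holomorphic outside $K\cup\tau K\cup B'$.

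At a point of $K\setminus N$, put $V=P+I_0P$. Then $\dim V=4$ and $V\cap TK=P$. By (\ref{retr}), every $J'$ on the segment from $I_0$ to $I'$ has its $(0,1)$-space in $T^{0,1}_{I_0}+V\otimes\CC$, which has dimension $n+2$. So this $(0,1)$-space meets $V\otimes\CC$ in dimension two, and $J'V=V$. Let $\pi$ be the projection along $V$ to the $\omega$-orthogonal complement of $V$, and put $\alpha=\pi^*\omega$. Then
\begin{equation}\label{cone}
\alpha(e,J'e)=\omega(\pi e,J'\pi e)\geq0,
\end{equation}
with equality only for $e\in V$. On the other hand $\alpha|_{TK}=0$, since $\dim\pi(TK)\leq1$. Almost everywhere on $K$, the tangent plane of $T$ lies in $TK$. By (C2) and (\ref{cone}) it also lies in $V$. So it is $P$.

Let $\Gamma$ be the set of points of $K\setminus N$ in the closure of $\spt T\setminus K$. Near such a point we use the coordinates of Step 1. By King's theorem, $\spt T\setminus K$ is a complex curve. Remove $\RR^n$ from it and add the conjugate curve. By Alexander's theorem the closure is a complex curve. Hence $\Gamma$ lies locally in a real analytic set of dimension at most one.

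It follows that $\Gamma\cup N$ has no area. Since $K_t$ contains no analytic arc, $(\Gamma\cup N)\cap K_t$ is a closed zero-dimensional subset of $K_t$, so its complement in $K_t$ is connected.

Near a point of $K\setminus(\Gamma\cup N)$, the current $T$ is closed, supported in $K$ and tangent to the fibers. So it is a finite sum of fibers. (If $\dim K=3$, it is locally the boundary of an integer valued function of bounded variation, which can depend only on $t$.) By connectedness, the multiplicity along each $K_t$ is constant. Therefore the part of $T$ on $K\cup\tau K$ is a sum of slices, and the claim follows. Let $I_1=J_\nu$ for a large $\nu$.

\emph{Step 3: passing to $I_*$.} Interpolate in the same way between $I_*$ on $\overline K\cup\tau\overline K$ and $I_1$. Along $K$, all structures on the segment preserve $P$. Applying (\ref{cone}) with $V=P$, we see that a limit cycle is tangent to $P$ on $K$. It is therefore $I_1$-holomorphic outside $B'$, and lies in $\CO_{B'}$.

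So we get an admissible structure which equals $I_*$ on $Y$. Replacing it by $I_*$ in a thin neighborhood of $Y$ and smoothing it elsewhere are $C^0$-small changes. They give $\widehat I$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{noarc}]
Choose any analytic structure. A function close to $t$ in the Whitney $C^\infty$ topology is the composition of $t$ with a diffeomorphism. So it suffices to show that a generic function is constant on no analytic arc.

Fix a compact ball in an analytic chart, and an integer $m$. Consider the arcs $\gamma:(-1/m,1/m)\to X$ in this ball with $|\gamma'(0)|=1$, which extend holomorphically to the disc of radius $1/m$ with bound $m$. They form a compact family, so the functions which are constant on one of them form a closed set. By Baire's theorem it remains to show that this set has no interior.

Put $g(x)=\sum_j(2+\cos x_j)^{-j}$. This function is not constant on any line, since the last nonconstant term has complex poles of higher order than the others. Given a function $f$ and an integer $\ell$, add $\nu^{-\ell}g(\nu x)$ to $f$, cut off outside the ball. This perturbation tends to zero in $C^{\ell-1}$ as $\nu\to\infty$. If the sum is constant on an arc $\gamma_\nu$ of the family, then
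$$g\big(\nu\gamma_\nu(s/\nu)\big)=c_\nu-\nu^\ell f\big(\gamma_\nu(s/\nu)\big).$$
The derivative of order $\ell+1$ of the right side is $O(1/\nu)$. Along a subsequence, the left side converges smoothly to the restriction of $g$ to a line. This restriction is then a bounded polynomial, hence constant, a contradiction.
\end{proof}

\section{Cancellation of two opposite curves}\label{sec:whitney}
\begin{theorem}\label{whitney}
Let $J$ be good, and let $C_0$ and $C_1$ be two distinct opposite $J$-curves. There is $J'\in\CJ$ whose curves are exactly the $J$-curves other than $C_0$ and $C_1$. It equals $J$ near these curves, and it is integrable near $L\cup\bx$.
\end{theorem}

Monotonicity is not needed here. We use two lemmas, whose proofs are postponed to the end of this section. We regard an element of a cokernel as a solution of the adjoint equation.

\begin{lemma}\label{oper}
Let $O$ be an open disc whose closure lies in $S^+$ and contains no marked point.
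\begin{enumerate}
\item[(a)] Let $D$ be an invertible normal operator. There is a smooth path $D^s$, $0\leq s\leq1$, starting at $D$ and obtained by adding terms of order zero supported in $O^\pm$, with the following properties. For $s<1$, $D^s$ is invertible. The kernel and cokernel of $D^1$ are lines $\RR\xi$ and $\RR\eta$, and $\langle\eta,\partial_sD^s|_{s=1}\xi\rangle\neq0$. The section $\xi$ has no unmarked zero in $S^+$.
\item[(b)] Let $D_t$, $0\leq t\leq1$, be normal operators of index zero, equal to $\dbar$ near an unmarked point $z_0\in S^+\setminus\overline O$. Suppose $D_t\xi_t=0$, where $\xi_t$ has no zero in $O$. Let $H_t$ be a path of complex hyperplanes in the fiber at $z_0$. Suppose that for $t=0,1$ the cokernel is a line $\RR\eta_t$ with $\eta_t(z_0)|_{H_t}\neq0$. Then this can be achieved for all $t$ by adding terms of order zero which are supported in $O^\pm$, annihilate $\xi_t$, and vanish for $t=0,1$.
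\end{enumerate}
\end{lemma}

The second lemma is a case of Gromov's $h$-principle \cite[3.4.2]{G}.

\begin{lemma}\label{hprin}
Let $\Sigma$ be a compact connected oriented surface, and let $v_t:\Sigma\to M$, $t\in\Theta$, be a smooth family with $\int v_t^*\omega>0$. Suppose that $v_t^*\omega>0$ near $\partial(\Sigma\times\Theta)$. After a $C^0$-small deformation fixed near this boundary, $v_t^*\omega>0$ everywhere.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{whitney}]
We call the $J$-cycles \emph{old}. The index $j$ always takes the values $0$ and $1$.

\smallskip
\emph{Step 1: the family.} Apply Lemma \ref{oper}(a) to $C_j$, with a small disc $O$. We get $D^s_j$, $\xi_j$ and $\eta_j$. Take a path from $C_0$ to $C_1$ along which the orientations disagree. We deform it to a family $u_t$, defined for $t$ near $[0,1]$, whose normal velocity $\xi_t$ is the given $\xi_j$ at $t=j$. We allow smooth reparametrizations and keep the marked points fixed.

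Since $J$ is integrable near $L\cup\bx$, we can approximate the real loops by analytic loops through the real points of $\bx$ and complexify them. Near the other marked points we choose holomorphic discs. So $u_t$ is immersed with $J$-holomorphic image, and analytic in $(z,t)$, on a small closed neighborhood $\CN$ of $\RP^1$ and the marked points. By Lemma \ref{hprin} we make $u_t$ symplectic on the rest of $S$. We call the $u_t$ \emph{leaves}, and put
$$\Phi(z,t)=u_t(z),\qquad Y=\Phi(S\times[0,1]).$$

Choose compact connected surfaces $\Sigma_1\subset\mathrm{int}\,\Sigma_0\subset S^+$, obtained by removing smaller neighborhoods of $\RP^1$ and the marked points, so that $S^+\setminus\mathrm{int}\,\Sigma_1$ lies in the interior of $\CN$. Choose an unmarked point $z_0\in S^+\setminus\Sigma_0$ with $\eta_j(z_0)\neq0$. We take it so close to a marked point that the analytic arc $\gamma(t)=u_t(z_0)$ lies in a holomorphic coordinate ball.

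At finitely many non-real unmarked points with $t\neq0,1$, variations of the above kind can have arbitrary $1$-jets, subject to being holomorphic over $\CN$. So by general position we may assume the following.
\begin{itemize}
\item Each leaf meets $\bx$ only at its marked points.
\item $\Phi$ is an immersion at the points over $\Sigma_0\cup\{z_0\}$, and the images of these points miss $\bx$ and the other old cycles.
\item Each point of $\gamma$ has just one preimage under $\Phi$.
\item The same holds for the images of the points over $\Sigma_0$, except for finitely many transverse double points. These occur only for $n=3$, and they are not on $C_0\cup C_1$.
\end{itemize}

We next make both leaves tangent to $J$-complex lines at each double point $p$. There is nothing to do for a sheet over $\CN$. For another sheet, consider the tangent plane $P$ of the leaf and the tangent $3$-plane $V\supset P$ of the sheet. If $p\notin L$, then $V$ is transverse to the $3$-plane of the other sheet. If $p\in L$, the other sheet is the conjugate one, and transversality means that $V$ is transverse to both eigenspaces of $d\tau$.

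Join $P$ to a complex line by a generic path of positive symplectic planes. These planes meet the one or two fixed $3$-planes only in $0$, because meeting one has codimension two. So $V$ can be carried along and kept transverse. Lift this motion to a path $g_s$ in $Sp(6,\RR)$, in a Darboux chart at $p$. Composing many $C^1$-small Hamiltonian diffeomorphisms at widely separated scales gives a symplectomorphism which is supported near $p$, has derivative $g_1$ at $p$, and is $C^1$-close to some $g_s$ at every scale. We apply it to the sheet. This creates no new double point.

\smallskip
\emph{Step 2: a structure $J_*$ making all leaves holomorphic.} Give each leaf the conformal structure induced by a $J$-Hermitian metric, and apply (\ref{retr}) to its $(0,1)$-vector. The result equals $J$ over $\CN$, along $C_j$, and at the double points. It therefore extends to $J_*\in\CJ$, which equals $J$ outside a small neighborhood of the part of the family over $S\setminus\mathrm{int}\,\CN$. The normal operators $D_t$ of $J_*$ satisfy $D_t\xi_t=0$.

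Since $\gamma$ is analytic, there are holomorphic coordinates $(z,w)\in\CC\times\CC^{n-1}$ near it in which $\gamma(t)=(0,te_1)$ and the leaves are graphs $w=W(z,t)$ of holomorphic functions of $z$. We identify the normal bundle with the $w$-direction, so $\xi_t(z_0)=e_1$. Let $H=\{w_1=0\}\subset\CC^{n-1}$. As $n\geq3$, we can choose the coordinates so that $\eta_j(z_0)|_H\neq0$.

By changing the derivative of $J_*$ normal to the family, we can add to $D_t$ any term of order zero which annihilates $\xi_t$ and is supported in $\mathrm{int}\,\Sigma_1^\pm$ away from the double points. We first arrange $D_j=D_j^1$. Then, by Lemma \ref{oper}(b), we arrange that each $D_t$ has kernel $\RR\xi_t$ and cokernel $\RR\eta_t$, with $\eta_t(z_0)|_H\neq0$. We take $\eta_t$ continuous in $t$.

Let $\sigma_j$ be the sign of $\langle\eta_j,(D_j^s-D_j)\xi_j\rangle$ for $s$ slightly less than $1$. The frame $\xi_t\otimes\eta_t$ trivializes $\lambda$ along the family, and in this frame the orientation of $C_j$ is $\sigma_j$, up to a common sign. Since the curves are opposite, we may assume
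\begin{equation}\label{signs}
\sigma_0=1,\qquad\sigma_1=-1 .
\end{equation}
Choose a smooth path $b_t\in H$ with $\langle\eta_t(z_0),b_t\rangle>0$. Finally, choose a path $J^s$ from $J$ to $J_*$ whose normal operator at $C_j$ is $D_j^s$. We take the straight segment, and correct its normal derivative along $C_j$ over $\mathrm{int}\,\Sigma_1^\pm$.

\smallskip
\emph{Step 3: a box around $\gamma$.} Define functions $t(z,w)$ and $y(z,w)$ near $\gamma$ by
$$\re W_1(z,t)=\re w_1,\qquad y=w-W(z,t).$$
Note that $t$ depends only on $z$ and $w_1$. Put
$$U_r=\{|z|\leq r,\ |y|\leq r,\ -r\leq t\leq1+r\}.$$
Fix a small $\rho$ and let $U=U_\rho$. We may assume that $Y\cap U=\{y=0,\ 0\leq t\leq1\}$, that $J^s=J$ near $U$, and that $U$ misses $\tau U$, $\bx$, the other old cycles and $\Phi(\Sigma_0^\pm\times[0,1])$. Let $Z_0$ be a small closed neighborhood of $\bx$ and of the old cycles other than $C_j$. Nothing will be changed on $Z_0$.

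Call a cycle \emph{graphical} if its part in $U\cap\{|z|<\rho/2\}$ lies in $U_{\rho/2}$ and projects to the $z$-disc with degree one. Cycles close to a leaf with $t\in[0,1]$ are graphical.

Fix $\Lambda$ as Proposition \ref{absorb} requires for all structures $C^0$-close to $J$ and $J_*$. Consider the slices of $\Phi$ on $\Sigma_0\times[0,1]$. If a cycle in $\CS(J,\emptyset)$ involves a slice, then it contains the corresponding leaf, by unique continuation from the collars $\Sigma_0^\pm\setminus\Sigma_1^\pm$. By area it equals this leaf. So $\CS(J,\emptyset)$ consists of old cycles and leaves.

Put $B=U_R\cup\tau U_R$. As $R\to0$, this set shrinks to two arcs, which carry no mass. By semicontinuity we can therefore fix $R<\rho/2$ with the following property.
\begin{equation}\label{loc}
\parbox{0.85\textwidth}{If $I$ is sufficiently $C^0$-close to $J$, then every cycle near $\CS(I,B)$ is graphical or is supported in the interior of $Z_0$.}
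\end{equation}

Choose open discs $\Delta\ni0$ and $\Delta'$ with disjoint closures in $\{|z|<R\}$, such that
\begin{equation}\label{posit}
\langle\eta_t(z),b_t\rangle\geq c>0\qquad(z\in\Delta,\ t\text{ near }[0,1]).
\end{equation}
Choose smooth functions $\phi,\psi\geq0$ of $z$ which are positive exactly on $\Delta$ and $\Delta'$ respectively. Let $\beta$ be a cutoff function supported in the interior of $U$ and equal to $1$ on $U_{\rho/2}$. Let $\kappa>0$ be a small constant.

Suppose that $\widetilde J\in\CJ$ equals $J$ on $U$, and that $F$ is a small real function on $U$. We define $\widetilde J[F]$ by replacing $\widetilde J$ on $U$ by the structure with $(1,0)$-forms $dz$ and $dw-X\,d\bar z$, where
\begin{equation}\label{shear}
X=\beta\,\big(\kappa\,\psi(z)\,|y|^2e_1+F\,\phi(z)\,b_t\big).
\end{equation}
The function $z$ is holomorphic for this structure. So a graphical cycle which is holomorphic in $U$ is, over $|z|<\rho/2$, the graph of a solution of $\partial_{\bar z}w=X$, and $\beta=1$ on it. We write $t(z)$ for $t(z,w(z))$. Since $b_t\in H$, the function $w_1$ is holomorphic outside $\Delta'$.

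\smallskip
\emph{Step 4: making the leaves holomorphic outside $\Delta$.} Let $f(t)=t(t-1)$. The curves $C_j$ are holomorphic for $J^s[\kappa f]$, with normal operators
$$D_j^s-\kappa f'(j)\,\phi\,b_j\otimes dt .$$
We have $dt(\xi_j)=1$, $f'(0)=-1$ and $f'(1)=1$. By (\ref{signs}) and (\ref{posit}), the new term and $D_j^s-D_j$ point to the same side of the hypersurface of non-invertible operators at $D_j$. So for small $\kappa$ these operators are invertible for all $s\in[0,1]$.

For small $\kappa$, the structure $J[\kappa f]$ has only the old cycles, by (C4) and the regularity of $C_j$. Apply Lemma \ref{germ} at $C_0$ and $C_1$. We obtain $I$, close enough to $J$ for (\ref{loc}), which has only the old cycles and equals $I_*:=J_*[\kappa f]$ near $C_0\cup C_1$. Choose $t_0>0$ so that $I=I_*$ near the leaves with $t\in[0,t_0]\cup[1-t_0,1]$.

From now on we use only the slices with $t\in\Theta=[t_0,1-t_0]$. We claim that $\CS(I,\emptyset)$ consists of the old cycles. A member which involves the slice at $t$ is graphical by (\ref{loc}). By unique continuation it contains the leaf $u_t$ outside $\Delta^\pm$. So $w-W(\cdot,t)$ vanishes outside $\Delta$. Its first component is holomorphic on $\Delta$, hence zero, and so $t(z)=t$. Thus
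$$\partial_{\bar z}\big(w-W(\cdot,t)\big)=\kappa f(t)\,\phi\,b_t .$$
The left side has integral zero and the right side does not. This proves the claim.

Now apply Proposition \ref{absorb} to $\Sigma_0\times\Theta$, with the double points removed from $K$. Let $Z$ be the union of $Z_0$, $U$, $\tau U$ and a small closed neighborhood of $C_0\cup C_1$. We obtain $\widehat I=\widehat J[\kappa f]$, where $\widehat J=J_*$ near $Y$, with two properties.
\begin{enumerate}
\item[(i)] Every $\widehat I$-cycle is supported in $Z$, and hence is old.
\item[(ii)] Every cycle which is $\widehat I$-holomorphic outside $B$ is graphical or is supported in $Z_0$.
\end{enumerate}

\smallskip
\emph{Step 5: the last change.} Let $\chi_\eps$ be a cutoff function which equals $1$ within distance $\eps$ of $Y\cap U$ and $0$ beyond distance $2\eps$. Put
$$F_\eps=\kappa\big((1-\chi_\eps)f(t)+\eps^5\chi_\eps\big),\qquad J_\eps=\widehat J[F_\eps].$$
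For small $\eps$ we have $J_\eps=\widehat I$ outside $B$. We will show that for small $\eps$ no $J_\eps$-curve is graphical. By (ii), the $J_\eps$-curves are then the $J$-curves other than $C_0$ and $C_1$.

Suppose that graphical $J_\eps$-curves converge to a cycle $T$ along a sequence $\eps\to0$. We first show that $T$ is a leaf. The graphs are locally bounded in $W^{1,4}$, so they converge to a graph $w$ with
\begin{equation}\label{limit}
\partial_{\bar z}w=\kappa\psi|y|^2e_1+a\,\phi\,b_{t(z)},
\end{equation}
where $a$ is a weak limit of the values of $F_\eps$. Let $E$ be the set of $z\in\Delta$ with $(z,w(z))\in Y$. On $\Delta\setminus E$ we have $a=\kappa f(t(z))$. If $E$ had measure zero, $T$ would be an $\widehat I$-cycle. By (i) it would be $C_0$ or $C_1$, for which $E=\Delta$. So $E$ has a point of density $z_1$. Put $t_1=t(z_1)\in[0,1]$.

On $\Delta$ the function $w_1$ is holomorphic, so $t(z)$ is smooth. The smooth function $g(z)=w_1(z)-W_1(z,t(z))$ vanishes on $E$, hence to infinite order at $z_1$. We have
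$$\partial_{\bar z}g=-\partial_tW_1\cdot\partial_{\bar z}t,$$
where $\partial_tW_1\neq0$ and $t$ is real. So $t(z)-t_1$ also vanishes to infinite order at $z_1$. It follows that the holomorphic function $w_1-W_1(\cdot,t_1)$ vanishes identically outside $\Delta'$.

Integrating the first component of (\ref{limit}) now gives $\int\psi|y|^2=0$. So $y=0$ on $\Delta'$. Then $w_1=W_1(\cdot,t_1)$ and $t(z)=t_1$ everywhere. Hence $y=w-W(\cdot,t_1)$ is holomorphic outside $\Delta$, and so it vanishes there. Integrating (\ref{limit}) again gives $\int a\phi=0$. But $a\leq0$, because $f(t_1)\leq0$. Thus $a\phi=0$ and $y=0$. By unique continuation and area, $T$ is the leaf $u_{t_1}$.

\smallskip
\emph{Step 6: the estimate.} Away from $\overline\Delta^\pm$ the structure $J_\eps$ does not depend on $\eps$. By (C4) the curves converge smoothly there, except possibly at the self-intersections of the leaf. They have genus zero, so the small circles around a self-intersection bound discs in the domain. These discs have small area, and there is no area left for a bubble. So the curves are irreducible and converge there as well.

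For each curve let $t=t(0,w(0))$. The curve is the graph of a normal section $\zeta$ of $u_t$, which vanishes at the marked points. Over $|z|<\rho/2$ we take $\zeta=w-W(\cdot,t)$. Then $\re\zeta_1(0)=0$, and
\begin{equation}\label{eq}
D_t\zeta=a\,\phi\,b_{t(z)}+Q,\qquad a(z)=F_\eps(z,w(z)).
\end{equation}
Here $Q=0$ on a fixed disc $\Delta_1\supset\overline\Delta$ disjoint from $\Delta'$, and $|Q|\leq o(1)(|\zeta|+|\nabla\zeta|)$ elsewhere. We have used that $\widehat J=J_*$ near $Y$. Below, $C$ denotes constants which depend only on data chosen before $\kappa$.

Put $m=\int|a|\phi$. Let $\zeta''$ be the Cauchy transform of $a\phi b_{t(z)}$, multiplied by a cutoff function which is supported in $\Delta_1$ and equals $1$ near $\overline\Delta$. Its first component is zero. Put $\zeta'=\zeta-\zeta''$. Then
$$\|D_t\zeta'\|_{L^4}\leq Cm+o(1)\|\zeta'\|_{W^{1,4}}.$$
The condition $\re\zeta'_1(0)=0$ defines a complement of $\ker D_t$. Therefore
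\begin{equation}\label{est}
\|\zeta'\|_{W^{1,4}}\leq Cm,\qquad\|Q\|_{L^4}\leq o(1)\,m,\qquad\sup_\Delta|t(z)-t|\leq Cm .
\end{equation}
The last inequality holds because $t(z)$ depends only on $\zeta_1=\zeta_1'$. Pairing (\ref{eq}) with $\eta_t$ gives
\begin{equation}\label{pair}
\int a\,\phi\,\langle\eta_t,b_{t(z)}\rangle=o(1)\,m .
\end{equation}

If $m=0$, then $\zeta=0$ and the curve is the leaf $u_t$. But $F_\eps>0$ on every leaf, both for $t\in[0,1]$ and for $t\notin[0,1]$. So $m>0$. By (\ref{posit}) and (\ref{pair}), $a(z_2)<0$ for some $z_2\in\Delta$. At this point $0<t(z_2)<1$ and $\chi_\eps<1$.

Since $f(t(z_2))<0$, the last inequality of (\ref{est}) shows that $a\leq\kappa(\eps^5+Cm)$ on $\Delta$. By (\ref{posit}) and (\ref{pair}), the negative part of $a$ is controlled by the positive part. Hence
$$m\leq C\kappa(\eps^5+m).$$
We take $\kappa$ so small at the start that $C\kappa\leq1/2$. Then $m\leq\eps^5$. Since $a$ is bounded,
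$$\|\zeta\|_\infty\leq Cm+C\|a\phi\|_{L^4}\leq Cm^{1/4}\leq C\eps^{5/4}.$$
For small $\eps$ this forces $\chi_\eps=1$ at $(z_2,w(z_2))$, a contradiction.

\smallskip
It remains to restore integrability near $L$, which may have been lost at double points in $L$. Choose an equivariant diffeomorphism near $L$ which fixes $L$, is the identity near the remaining curves and $\bx$, and carries $J$ to $J_\eps$ along $L$. Replace $J_\eps$ by the image of $J$ in a thin neighborhood of $L$. This change is $C^0$-small and is made away from the remaining curves. It creates no curve, by Gromov compactness for $C^0$-convergent structures \cite{IS}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{oper}]
We use the Sard--Smale theorem and unique continuation as in \cite[Chapter 3]{MS}.

(b) Suppose that a solution $\zeta$ of $D_t\zeta=0$ is a pointwise real multiple $g\xi_t$ on an open subset of $O$. Then $\dbar g=0$, so $\zeta\in\RR\xi_t$. Consequently, if $\zeta\notin\RR\xi_t$ is a solution and $\eta\neq0$ solves the adjoint equation, there is an allowed perturbation $\mathsf A$ with $\langle\eta,\mathsf A\zeta\rangle\neq0$. This gives transversality for the two problems below.

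Modulo $\xi_t$, the operator $D_t$ has index $-1$. So the pairs of a parameter $t$ and a line in its kernel form generically a manifold of dimension $-1$. Thus $\ker D_t=\RR\xi_t$.

Next allow simple poles at $z_0$ with residues in $H_t$. Modulo $\xi_t$, the extended operator has index $2(n-2)-1$. Its cokernel consists of those $\eta$ with $\eta(z_0)|_{H_t}=0$. The pairs of a parameter $t$ and a line in this cokernel form generically a manifold of dimension $5-2n<0$.

(a) Since $D$ is invertible, there is a solution with a simple pole at a point of $O$. Replace it on a small disc around the pole by a smooth section without zeros. This is possible because the complex rank is at least two. The resulting section $\xi'$ lies in the kernel of an allowed perturbation of $D$. As in (b), we can arrange that the kernel is $\RR\xi'$.

Near this operator the non-invertible ones form a hypersurface. Take a path from $D$ which crosses it transversally, and make the path generic. The pairs of a parameter and a line in the kernel are then cut out transversally. This means that each kernel is a line and each crossing is transverse. A zero at a given unmarked point of $S^+$ has codimension $2(n-1)>2$, so generically there are no such zeros. We stop at the first crossing.
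\end{proof}

\begin{proof}[Proof of Lemma \ref{hprin}]
There are one-forms $\alpha_t$, compactly supported in the interior of $\Sigma\times\Theta$, with $v_t^*\omega+d\alpha_t>0$. We can write $\alpha_t$ as a finite sum of terms $g^2dq$, each supported in a coordinate cube $(s,q,t)$. It suffices to add one form $d(g^2dq)$ to $v_t^*\omega$ with an arbitrarily small error.

After a small perturbation, each $v_t$ is an immersion, since $2n\geq6$. Over the cube, choose a field of symplectic planes which are $\omega$-orthogonal to $\partial_sv_t$. Use it to extend $v$ to a map $V(s,q,t,p)$, defined for small $p=p_1+ip_2$, with $V=v$ at $p=0$. For fixed $(q,t)$, the form $V^*\omega$ is closed of rank two, and its kernel along $p=0$ is spanned by $\partial_s$. Straighten the kernel and apply Darboux's theorem on a transversal. We may then assume that $V^*\omega=dp_1\wedge dp_2$ for fixed $(q,t)$.

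For fixed $t$ we therefore have $V^*\omega=dp_1\wedge dp_2+dq\wedge\theta$ for some one-form $\theta$. Substitute $p=\sqrt{2/\nu}\,g\,e^{i\nu q}$. The first term becomes $d(g^2dq)$. The second involves only $p$ and $\partial_sp$, which tend to zero as $\nu\to\infty$. So it tends to $v_t^*\omega$.
\end{proof}

\section{Reducible curves and the least number of real curves}\label{sec:wall}
In this section $M$ is monotone. Consider equivariant maps through $\bx$ from two copies of $S$ joined at a real unmarked point. Suppose that the components have classes $A'$ and $A''$ of positive area, with $A'+A''=A$, and carry the subsets $\bx'$ and $\bx''$ of $\bx$, with $k'$ and $k''$ points. Put
$$a'=c_1(A')+n-3-(n-1)k',$$
and define $a''$ in the same way. Then $a'+a''=n-3$. A \emph{wall} is a homotopy class of such maps with $a',a''\geq0$. These inequalities imply $k',k''\geq1$.

A nodal map $C$ has two real smoothings $C_\pm$, according to the sign of the gluing parameter. By linear gluing, $\lambda$ extends across the nodal maps. So an orientation $o$ of $\lambda_C$ defines a \emph{wall vector}
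$$[C_+,o]-[C_-,o]\in G .$$
Suppose that a path in $\CJ$ meets a single reducible curve $C$ transversally. By the gluing theorem, one branch of curves ends at $C$ for each smoothing. So $w(J)$ changes by plus or minus the wall vector (compare \cite[\S\S3--4]{C} and \cite{S}). The sign is given by the class of the velocity of the path in the one-dimensional cokernel of the nodal problem.

\begin{prop}\label{cross}
Let $J$ be good. For every wall vector $v$, with either sign, there is a good $J'$ with $w(J')=w(J)+v$.
\end{prop}
\begin{proof}
As in Step 1 above, represent the wall by $C=C'\cup C''$, where $C'$ and $C''$ are embedded symplectic spheres which are $J$-holomorphic near $L\cup\bx$. They meet only at the node $q$, with distinct tangent lines. We will use Proposition \ref{absorb} twice, with $\Theta$ a point. Each time $K$ is the interior of a surface $\Sigma_0$ in one component, chosen as before. Small perturbations do not change $w(J)$, and we use them to make the old cycles disjoint from $C\setminus\bx$.

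We first make $C''$ holomorphic. By unique continuation, a member of $\CS(J,\emptyset)$ which involves the slice of $C''$ has the form $mC''+T_0$, with $m\geq1$ and $T_0$ holomorphic. By Lemma \ref{generic}(b), with the two components exchanged, there is none for generic $J$. So Proposition \ref{absorb} gives $J_1$ which makes $C''$ holomorphic, has the same cycles as $J$, and equals $J$ near these cycles and near $L\cup\bx$.

Perturb $J_1$ generically, keeping $C''$ holomorphic. Since $a''\geq0$, the normal operator of $C''$ becomes surjective. Since $a''\leq n-3$, no nonzero element of its kernel has its value at $q$ in the direction of $C'$. For the slice of $C'$, Lemma \ref{generic}(b) shows that $\CS(J_1,\emptyset)$ consists of the old cycles and $C$.

Construct $J_*$ from $J_1$ as in Step 2, so that $C'$ is holomorphic too. The normal operator $D$ of $C$ acts on pairs of sections whose values at $q$ agree in $T_qM/(T_qC'+T_qC'')$. Its index is $a'+a''-(n-2)=-1$. By the previous paragraph, no nonzero element of its kernel or cokernel vanishes on $C'$. So a generic term of order zero on $C'$ makes $D$ injective. Its cokernel is then a line $\RR\eta$.

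Choose a non-real point $z_0\in C'$ near a marked point, with $\eta(z_0)\neq0$. Choose holomorphic coordinates there with $C'=\{w=0\}$, and $b\in H$ with $\langle\eta(z_0),b\rangle\neq0$. Now repeat Steps 3 and 4 of the proof of Theorem \ref{whitney} with no variable $t$, with $y=w$, and with $f=-1$. Lemma \ref{germ} is not needed, since the box misses the old cycles. We include neighborhoods of $C''$ and $L$ in $Z$. We obtain $\widehat J$, equal to $J_*$ near $C$, such that $\widehat J[-\kappa]$ has only the old cycles. Moreover, every cycle which is holomorphic for it outside $B$ is close to an old cycle or to $C$.

Consider the path
$$J_{\eps,s}=\widehat J[-\kappa(1-s\chi_\eps)],\qquad0\leq s\leq1 .$$
Let $T$ be a limit, as $\eps\to0$, of $J_{\eps,s}$-cycles which are not old. Step 5 applies. It is simpler here, since $w_1$ vanishes on a set of positive measure. It shows that $T$ contains $C'$. The current $T-C'$ is holomorphic and close to $C''$, where the structure is $J_1$. By Lemma \ref{generic}(b) it equals $C''$. So $T=C$.

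A reducible $J_{\eps,s}$-curve is therefore, for small $\eps$, the graph of a pair of small sections. They satisfy the matching condition at $q$ up to a term of higher order. So (\ref{eq}), the first two inequalities of (\ref{est}), and (\ref{pair}) hold with $D$ in place of $D_t$. Now $a\leq0$ everywhere, and $\langle\eta,b\rangle$ has a constant sign on $\Delta$. Hence $m=0$. Thus the curve is $C$, and $s=1$.

Near $C$ the velocity of the path is $\kappa\phi b$, which pairs nontrivially with $\eta$. So if we continue slightly beyond $s=1$, the path crosses exactly one reducible curve, transversally. We perturb its end to be good. Replacing $b$ by $-b$ keeps $D$ and reverses the class of the velocity in the cokernel. So both signs occur.
\end{proof}

Let $\overline G$ be the quotient of $G$ by the wall vectors. Say that two types are in the same \emph{class} if a chain of walls joins them. Then $\overline G$ has one summand for each class. The summand is $\ZZ$ if $\lambda$ can be oriented on the class compatibly with its walls, and it is $\ZZ/2$ otherwise. Let $\chi(J)$ be the image of $w(J)$ in $\overline G$. Let $\|\chi(J)\|$ be the sum of the absolute values of its components, where the nonzero element of $\ZZ/2$ has absolute value one.

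\begin{theorem}\label{min}
Let $M$ be monotone and $n\geq3$.
\begin{enumerate}
\item For every good $J$ there is a good $J'$ with exactly $\|\chi(J)\|$ curves.
\item If $n$ is odd and $L$ is orientable, then $\chi=\chi(J)$ does not depend on $J$, and $\|\chi\|$ is the least number of $J$-curves over all generic $J\in\CJ$.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose one type in each class. There is a lift of $\chi(J)$ to $G$ which is supported on these types and has the same norm. By Proposition \ref{cross}, this lift is $w(J_1)$ for some good $J_1$. As long as there are two opposite curves, remove them by Theorem \ref{whitney}, and perturb the result to a good structure. When no opposite pair is left, the number of curves is $\|\chi(J)\|$. This proves (1).

In the situation of (2), Lemma \ref{generic}(c) shows that along a generic path $w(J)$ changes only by wall vectors. So $\chi$ is constant. Each curve contributes an element of norm one, so there are always at least $\|\chi\|$ curves.
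\end{proof}

\section{The case of dimension six and of projective spaces}\label{sec:app}
\subsection{Proof of Theorem A}
Fix an orientation and a spin structure on $L$. Welschinger's sign is attached to an invertible normal operator, and it changes when the operator crosses the hypersurface of non-invertible ones \cite[\S3]{W3}. So it is given by an orientation of $\lambda$, which varies continuously with $\bx$. It defines a homomorphism $G\to\ZZ$ which takes each $[u,o]$ to $\pm1$. Welschinger's count does not depend on $J$, so by Proposition \ref{cross} this homomorphism vanishes on the wall vectors. Thus each class $c$ has an integer $\chi_c$, and the Welschinger invariant is $\sum_c\chi_c$.

We show that all $\chi_c$ are equal. By the hypothesis on $\pi_2(M,L)$, any two maps $u_0,u_1\in\mathcal B$ are joined by an equivariant homotopy $u_t$ which need not pass through $\bx$. Move the marked points of $u_0$ to those of $u_1$. Generically their images form a loop of unordered real configurations, which is induced by an equivariant Hamiltonian isotopy $h_t$. Then $h_t^{-1}\circ u_t$ is a path in $\mathcal B$. So $h_1$ takes the type of $u_0$ to the type of $u_1$.

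The map $h_1$ preserves $\bx$, the walls and the signs. Since $\chi$ does not depend on $J$, the classes of $u_0$ and $u_1$ have the same $\chi_c$. Hence $\|\chi\|=|\sum_c\chi_c|$, and Theorem \ref{min} applies.

For $(\CP^3,\RP^3)$ and for the ellipsoid, $\pi_2(M,L)\cong\ZZ$ is detected by area, so the hypothesis holds. \qed

\subsection{Proof of Theorem B}
In degree $d$, the equation (\ref{dim}) reads $k=d+1+2(d-1)/(n-1)$. Any two configurations are related by an equivariant Hamiltonian isotopy, so we may take $\bx$ generic. For $d=1$ the standard structure has one curve. For $1<d<n$ it has none, because $\bx$ contains $d+2$ independent points. So we assume $d\geq n$, and then $k\geq n+3$. By Theorem \ref{min}(1), it suffices to show that $\overline G=\ZZ/2$.

\emph{There is only one class.} Fix lifts $\widetilde x_i\in S^n$ of the points. Lift the oriented real loop of a map in $\mathcal B$ to $S^n$, starting at $\widetilde x_1$. It passes through the points $\pm\widetilde x_i$, $i\geq2$, in some order. This gives a signed word with $k-1$ letters. The word determines the type, because $S^n$ is simply connected and a disc with given boundary is determined up to homotopy by its area.

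Consider a wall whose component of degree $d'$ carries $k'$ points other than $x_1$. Crossing it reverses a block of $k'$ consecutive letters and multiplies their signs by $(-1)^{d'}$; see (\ref{glue}) below. Any block can occur. We use three kinds of walls.
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
$d'$ & $k'$ & $a'$\\ \hline
$1$ & $2$ & $0$\\
$2$ & $3$ & $2$\\
the odd one of $n-2$, $n-1$ & $d'+2$ & $n-5$ or $n-3$\\ \hline
\end{tabular}
\end{center}
Since $n\geq5$, we have $0\leq a'\leq n-3$ and $d'<d$ in each case.

Attach to each letter the product of its sign and $(-1)^{\text{position}}$. The first kind of wall exchanges two neighbors and keeps these products. So we can permute the letters freely. The third kind changes the products of exactly $k'$ letters. Here $k'$ is odd and less than $k-1$, so these changes generate all changes of the products. Hence all types are in one class.

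\emph{The class is not orientable.} The second kind of wall has the same effect on a word as three walls of the first kind:
$$(a,b,c)\to(-b,-a,c)\to(-b,-c,a)\to(c,b,a).$$
So we get a loop through four walls, along which we compute $\lambda$. We may let the points move together with their lifts, since the space of lifted configurations is simply connected. We may then use algebraic curves. Their real moduli space is smooth near curves with one node, and $\lambda$ is the relative orientation bundle of the evaluation map.

An algebraic curve is given by $f\in\RR[t]^{n+1}$ of degree $d$ and marked points $t_1=\infty,t_2,\dots,t_k$. We divide by positive scalars and by increasing affine changes of $t$. For a fixed word these data form a connected set. We orient it by the coefficients of $f$ and by $dt_2\wedge\dots\wedge dt_k$, and we orient the target by the lifts to $S^n$.

Near a wall, write
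\begin{equation}\label{glue}
f(t)=\sum_{j<d'}\eps^{d'-j}c_j(t-t_0)^j+\sum_{j\geq d'}c_j(t-t_0)^j,\qquad t_i=t_0+\eps s_i,
\end{equation}
where $i$ runs over the block, and two of the $s_i$ are fixed to be $0$ and $1$. The $c_j$, $t_0$, $\eps$, the free $s_i$ and the remaining $t_i$ are coordinates across the wall $\eps=0$. The Jacobian from these coordinates to the old ones is $\pm\eps^e$, where
$$e=(n+1)\frac{d'(d'+1)}2+k'-2 .$$
For the first kind of wall $e=n+1$, and for the second kind $e=3(n+1)+1$. The total along our loop is $6(n+1)+1$, which is odd. So $\overline G=\ZZ/2$. \qed

\subsection{Proof of Theorem C}
In sections 2--4 and in Lemma \ref{generic}(a), we omit $\tau$, $L$ and $\RP^1$, and we read $S$ for $S^+$. The operators are still real linear of index zero. The set $\CN$ is a union of discs around the marked points, and $z_0$ can be chosen because $k\geq1$. The proof of Theorem \ref{whitney} is otherwise unchanged.

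Since $M$ is simply connected, there is one type. The bundle $\lambda$ has its complex orientation, so $G=\ZZ$, and $w(J)$ is the Gromov--Witten invariant. We start from a good $J$ and cancel opposite pairs until none is left. \qed

\section{Remarks on transversality}\label{sec:mod}
We collect the dimension counts used above.

\begin{lemma}\label{generic}
Let $M$ be monotone. In (a) and (b), let $J$ be integrable near $L\cup\bx$, and consider perturbations supported outside a small neighborhood of $L\cup\bx$.
\begin{enumerate}
\item[(a)] A generic perturbation of $J$ is good. Its cycles meet a given invariant embedded surface only in $\bx$, provided that this surface meets $L$ in a circle.
\item[(b)] Let $C'\cup C''$ be as in Proposition \ref{cross}. Consider closed real holomorphic currents $T_0$ through $\bx''$, with $\omega(T_0)\leq\omega(A'')$ and $C'\cup\spt T_0$ connected. For a generic perturbation there is none. For a generic perturbation among those making $C''$ holomorphic, the only one is $C''$.
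\item[(c)] If $n$ is odd and $L$ is orientable, then along a generic path in $\CJ$ every curve is either simple and irreducible, or belongs to a wall and is crossed transversally.
\end{enumerate}
\end{lemma}
\begin{proof}
By (C3), each current in question is a sum of multiples of $\ell$ distinct simple curves, with classes $A_i$ and genera $g_i$. No closed holomorphic curve lies in a small neighborhood of $L\cup\bx$, where $\omega$ is exact. So the usual transversality for simple curves and their evaluation maps holds equivariantly \cite{MS,W1,W3}.

The real dimension of a space of invariant configurations is the complex dimension expected without the involution. A component contributes $c_1(A_i)+(n-3)(1-g_i)$, and a point of $\bx$ costs $n-1$. An incidence between components, an incidence with a fixed surface, and a singular point each cost at least $n-2$. So cycles with given data form a space of dimension at most
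\begin{equation}\label{count}
\sum_ic_1(A_i)-c_1(A)-(\ell-1)-(n-3)\sum_ig_i .
\end{equation}
By monotonicity $\sum c_1(A_i)\leq c_1(A)$, with equality only if all multiplicities are one.

(a) By (\ref{count}), each cycle is a single simple curve in a zero-dimensional regular moduli space. Singular points and further incidences would make the dimension negative. Each cycle is isolated by (C4), so there are finitely many by (C1).

(b) If $T_0$ contains $C''$, it equals $C''$ by area. Otherwise transversality applies to all of its components. Connectedness requires at least $\ell$ incidences, among the components or with $C'$. So the dimension is at most
$$c_1(A'')+\ell(n-3)-\ell(n-2)-(n-1)k''=a''-(n-3)-\ell<0 .$$

(c) Along a path we add one to (\ref{count}). Since $L$ is orientable, invariant curves have even Chern number. This excludes multiple covers with $\ell=1$. The remaining case is that of two components of multiplicity one with no further incidence. They are not conjugate, since they would then meet at a real point of $\bx$, which costs $n-1$. So both are invariant, and the node is real. Each component exists along the path, so $a',a''\geq-1$. Both numbers are even because $n$ is odd. Hence $a',a''\geq0$.
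\end{proof}

\end{document}
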